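\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Centralizers of small rank or order]{Automorphisms of finite groups with centralizers of small rank or order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\f$ be an automorphism of arbitrary order $n$ of a finite group $G$. We prove that if $G$ is nilpotent and $C_G(\f)$ has rank $r$, then $G$ has a characteristic subgroup $N$ whose derived length is bounded in terms of $n$ alone, while the rank of $G/N$ is bounded in terms of $n$ and $r$. This was known for prime $n$. If $G$ is any finite group of order coprime to $n$, we obtain a characteristic series of $n$-bounded length whose factors are abelian or of $(n,r)$-bounded rank. We also prove that if $|C_G(\f)|=m$, then $G$ has a soluble subgroup of $(m,n)$-bounded index and $n$-bounded derived length, provided that $\f$ normalizes a Sylow $p$-subgroup for each prime $p$ dividing $n$. This covers all nilpotent groups, all coprime automorphisms, and all automorphisms of prime-power order.
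\end{abstract}

\maketitle

\section{Introduction}

A finite group has rank at most $r$ if none of its subgroups needs more than $r$ generators. An automorphism $\f$ of a finite group $G$ gives rise to two mutually dual objects, the set of commutators $g^{-1}g^{\f}$ and the centralizer $C_G(\f)$. One can ask what a restriction of rank type on either of them says about $G$. For commutators this was answered by C.~Acciarri, R.~M.~Guralnick, E.~I.~Khukhro, and P.~Shumyatsky \cite[Theorem~1.4]{agks}: if $A$ acts coprimely on $G$ and every set of commutators $[g,a]$ generates an $r$-generator subgroup, then the rank of $[G,A]$ is bounded in terms of $r$.

In this paper we answer the question for centralizers. A quantity is called $(a,b,\dots)$-bounded if it has an upper bound depending on $a,b,\dots$ only. Our main result needs no assumption on the order of the automorphism.

\begin{theorem}\label{t-nilp}
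Let $G$ be a finite nilpotent group with an automorphism $\f$ of order $n$ such that $C_G(\f)$ has rank $r$. Then $G$ has a characteristic subgroup $N$ of $n$-bounded derived length such that $G/N$ has $(n,r)$-bounded rank.
\end{theorem}

The quotient of bounded rank cannot be omitted. For odd $p$, the first congruence subgroup of $SL_2(\Z/p^e)$ has an involutory automorphism with cyclic centralizer, and its derived length grows with $e$. In this example every factor of the derived series contains fixed points. So one cannot reduce the theorem to the fixed-point-free case by cutting a normal series into boundedly many pieces.

For coprime automorphisms we obtain a result on arbitrary finite groups.

\begin{theorem}\label{t-rank}
Let $G$ be a finite group with an automorphism $\f$ of order $n$ coprime to $|G|$ such that $C_G(\f)$ has rank $r$. Then $G$ has a characteristic series of $n$-bounded length in which every factor is abelian or has $(n,r)$-bounded rank.
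\end{theorem}

When the order of the centralizer is bounded, we obtain a subgroup of bounded index. Its derived length again does not depend on the centralizer.

\begin{theorem}\label{t-order}
Let $G$ be a finite group with an automorphism $\f$ of order $n$ such that $|C_G(\f)|=m$. Suppose that $G$ has a $\f$-invariant Sylow $p$-subgroup for every prime $p$ dividing $n$. Then $G$ has a characteristic soluble subgroup of $(m,n)$-bounded index and $n$-bounded derived length.
\end{theorem}

The hypothesis on Sylow subgroups holds automatically if $G$ is nilpotent, if $(|G|,n)=1$, if $n$ is a prime power, or if $m=1$. We do not remove it in general; see Remark~\ref{r-last}. The classification of finite simple groups enters Theorems~\ref{t-rank} and~\ref{t-order} through known reductions to soluble groups.

Theorem~\ref{t-nilp} also has a consequence for infinite groups.

\begin{corollary}\label{c-prop}
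Let $G$ be a pro-$p$ group with a continuous automorphism of order $n$ coprime to $p$ whose centralizer has finite rank $r$. Then $G$ has a closed normal soluble subgroup $N$ of $n$-bounded derived length such that $G/N$ is $p$-adic analytic of $(n,r)$-bounded rank.
\end{corollary}

For Lie rings, results of this kind have long been available. V.~A.~Kreknin \cite{kr} proved in 1963 that a Lie ring with a fixed-point-free automorphism of order $n$ has $n$-bounded derived length. N.~Yu.~Makarenko and E.~I.~Khukhro \cite{mk04} extended this to automorphisms with few fixed points. The analogues for groups are stated as conjectures in \cite{kms}; see also \cite{khu25}. Even the fixed-point-free case is listed as open in \cite{bm}.

For groups, the fixed-point-free case was settled for prime $n$ by G.~Higman \cite{hig} and for $n=4$ by L.~G.~Kov\'acs \cite{kov}. For the same orders, the conclusion of Theorem~\ref{t-order} is due to Khukhro \cite{khu90} and to Makarenko and Khukhro \cite{mk06}. It is also known for $p$-automorphisms of $p$-groups (see \cite{book}), and there is a version for $n=2^k$ under an additional nilpotency condition \cite{kms}. Theorem~\ref{t-nilp} was proved for $n=2$ by Shumyatsky \cite{shu}, and for prime $n$ by Khukhro \cite{khu08}, with $N$ of bounded nilpotency class. For general $n$ there are bounds for the Fitting height, due to B.~Hartley and I.~M.~Isaacs \cite{hi}, V.~D.~Mazurov and Khukhro \cite{mazk}, and Khukhro \cite{khu25}.

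The difficulty for composite $n$ is that the associated Lie ring retains the nilpotency class of a group but not its derived length. We therefore study modules for a $p$-group, by induction on the number of eigenvalues of $\f$ that have large multiplicity. The starting point is that a module remains the sum of the eigenspaces of $\f$ when each eigenspace is moved by its own group element (Lemma~\ref{l-move}). The induction yields two inclusions, in Lemmas~\ref{l-A} and~\ref{l-B}, which together force a large normal subgroup to act nilpotently.

Several ideas come from elsewhere. In \S\,3 we use a dual form of Kreknin's induction, and we adapt the construction of large characteristic subgroups from \cite{kkmm}. Turning derivations into automorphisms by adjoining variables of square zero is a standard device. In \S\,6 the theorems of P.~Hall and G.~Higman \cite{hh} and of Hartley \cite{har80} are applied in the same way as in \cite[Lemma~2.7]{agks}.

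\section{Preliminaries}

Groups are finite unless we say otherwise. Operators act on the right, commutators are left-normed, and $[V,{}_kN]=[V,N,\dots,N]$ with $k$ copies of $N$. We write $\rk$ for the rank.

\begin{lemma}\label{l-std}
Let $\f$ be an automorphism of a group $G$.
\begin{itemize}
\item[\rm (a)] If $N$ is a $\f$-invariant normal subgroup, then $|C_{G/N}(\f)|\le|C_G(\f)|$. If $\f$ is coprime, then $C_{G/N}(\f)=C_G(\f)N/N$ and $[G,\f,\f]=[G,\f]$.
\item[\rm (b)] A group of automorphisms of a $p$-group of rank $t$ has $t$-bounded rank.
\item[\rm (c)] Every $p$-group has a characteristic abelian subgroup with metabelian centralizer.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is standard, and for (b) see \cite[\S\,1]{agks2}. For (c), let $C$ be a critical subgroup of a $p$-group $P$ \cite[Theorem~5.3.11]{gore}. Then $C_P(Z(C))$ stabilizes the series $C\ge Z(C)\ge1$, so its derived subgroup lies in $C_P(C)=Z(C)$.
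\end{proof}

\begin{theorem}[{Kreknin \cite{kr}; see \cite[Ch.~7]{book}}]\label{t-kr}
Let $\f$ be an automorphism of a Lie ring $L$ with $\f^n=1$. Then the term $(nL)^{(2^n)}$ of the derived series of $nL$ lies in the ideal generated by $C_L(\f)$.
\end{theorem}

\begin{theorem}[{\cite[Theorems~1 and~3]{kkmm}}]\label{t-char}
Let $N$ be a subgroup of derived length $d$ in a group $G$.
\begin{itemize}
\item[\rm (a)] If $|G:N|\le t$, then $G$ has a characteristic subgroup of $(d,t)$-bounded index and derived length at most $d$.
\item[\rm (b)] If $G$ is a $p$-group, $N$ is normal, and $\rk G/N\le t$, then $G$ has a characteristic subgroup of derived length at most $d$ with quotient of $(d,t)$-bounded rank.
\end{itemize}
\end{theorem}

We need the next theorem only in the special case stated here.

\begin{theorem}[Shalev \cite{sha}]\label{t-sha}
A $p$-group of rank $t$ with a fixed-point-free coprime automorphism has $t$-bounded derived length.
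\end{theorem}

For a $p$-group $G$ and $t\ge1$, let $R_t(G)$ be the intersection of all normal subgroups $N$ with $\rk G/N\le t$. Let $R_t^a$ denote the $a$-th iterate of $R_t$. The subgroups $R_t^a(G)$ are characteristic and decrease as $a$ or $t$ increases. We have $R_t(G)\le G'$, because $G/G'$ is a direct product of cyclic groups. Taking inverse images of normal subgroups shows that every homomorphism $G\to G_1$ maps $R_t^a(G)$ into $R_t^a(G_1)$.

In \S\S\,3 and 4 we fix a prime $p\nmid n$ and a primitive $n$-th root of unity $\omega$. The ring $\OO=\Z_p[\omega]$ is a discrete valuation ring with maximal ideal $p\OO$. In those sections all modules and Lie algebras are finite and are taken over $\OO$.

The rank of a module is its minimum number of generators over $\OO$. It does not increase on passing to submodules or quotients, it is subadditive in extensions, and $\rk\Hom(A,B)=\rk A\cdot\rk B$. The \emph{corank} of a submodule is the rank of the quotient. The rank of a linear map is the rank of its image.

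\begin{lemma}\label{l-few}
Let $A$ be a module of rank at most $m$. If a family of submodules has sum $A$, then so does a subfamily of at most $m$ members. The same holds for families with zero intersection.
\end{lemma}

\begin{proof}
Consider $A/pA$ and the socle of $A$, respectively. Both are vector spaces of dimension $\rk A$ over $\OO/p\OO$.
\end{proof}

If $\f$ acts on a module $A$ and $\f^n=1$, then $A=\bigoplus_{i\in\Z/n}A_i$, where $\f$ acts on $A_i$ as $\omega^i$. We put $A_I=\bigoplus_{i\in I}A_i$ for $I\subseteq\Z/n$. The $\f$-invariant submodules are exactly the graded ones. We grade $\Hom(A,B)$ by the conjugation action of $\f$, so that a map of degree $j$ sends $A_i$ into $B_{i+j}$.

\section{Nilpotent Lie algebras}

In this section we prove a rank analogue of the Makarenko--Khukhro theorem for algebras of bounded class. An ideal is called characteristic if it is invariant under all $\OO$-linear automorphisms.

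\begin{proposition}\label{p-lie}
Let $L$ be a nilpotent Lie algebra of class at most $c$ with an automorphism $\f$ such that $\f^n=1$ and $\rk L_0\le r$. Then $L$ has a characteristic ideal of $(c,n,r)$-bounded corank and $n$-bounded derived length.
\end{proposition}

For a sequence $x=(x_1,\dots,x_k)$ in $L$ with $0\le k<c$, write $[y,x]=[y,x_1,\dots,x_k]$. Given a submodule $A$ of an ideal $K$, put
$$A(x)=\{y\in K\mid [y,x']\in A\text{ for every subsequence }x'\text{ of }x\},$$
where the empty subsequence is included. If $A$ has corank at most $t$ in $K$, then $A(x)$ has corank at most $2^ct$ in $K$. If $A$ is a subalgebra, then so is $A(x)$, by the Leibniz rule.

\begin{lemma}\label{l-inv}
Let $L$ be nilpotent of class at most $c$, and let $K$ be an ideal invariant under a group $\Gamma\le\Aut L$. Suppose that a multilinear commutator $w$ of weight $d$ vanishes on a submodule $N$ of corank at most $t$ in $K$. Then $w$ vanishes on a $\Gamma$-invariant ideal of $L$ that has $(c,d,t)$-bounded corank in $K$.
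\end{lemma}

\begin{proof}
Suppose that $w(N,\dots,N,B,\dots,B)=0$ with $l\ge1$ copies of $N$, where $B$ is a $\Gamma$-invariant ideal with $N\le B\le K$. This holds initially with $l=d$ and $B=K$. Let $B_1\le B$ be the smallest $\Gamma$-invariant ideal containing $N$. By Lemma~\ref{l-few},
$$B_1=\sum_{i=0}^t[N,x^{(i)}]^{\gamma_i}$$
for some sequences $x^{(i)}$ and some $\gamma_i\in\Gamma$, with $x^{(0)}$ empty and $\gamma_0=1$.

Let $\tilde x$ denote a sequence $x=(x_1,\dots,x_k)$ written backwards. Then
$$w\big(N(\tilde x),\dots,N(\tilde x),[N,x],B,\dots,B\big)=0.$$
This follows by induction on $k$: apply the derivation $\operatorname{ad}x_k$ to the same equation for $x'=(x_1,\dots,x_{k-1})$, and note that $N(\tilde x')$ contains both $N(\tilde x)$ and $[N(\tilde x),x_k]$.

The submodule $N_1=\bigcap_iN(\tilde x^{(i)})^{\gamma_i}\le N$ has $(c,t)$-bounded corank in $K$. It satisfies $w(N_1,\dots,N_1,B_1,\dots,B_1)=0$ with $l-1$ copies of $N_1$. After $d$ such steps we reach the required ideal.
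\end{proof}

Now let $L$ be as in Proposition~\ref{p-lie}. For a characteristic ideal $K$ and $t\ge1$, let $\rho_t(K)$ be the intersection of all the $A(x)$, where $A$ runs over the subalgebras of corank at most $t$ in $K$. This is a characteristic ideal of $L$ contained in $[K,K]$. It decreases when $K$ decreases or $t$ increases.

\begin{lemma}\label{l-kr}
Let $0\le k<n$ and $a_k=2^{k+1}-1$. Let $A$ be a graded subalgebra of a characteristic ideal $K$ such that $\rk K_j/A_j\le m$ for $k<j<n$. Then $\rho_t^{a_k}(K)\le A$ for some $t$ depending only on $m,n,r$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k=0$, then $A$ has corank at most $r+nm$ in $K$, and the claim is clear.

Let $k\ge1$, and let $F$ be the field of fractions of $\OO$. Consider a linear map $\lambda\colon K\to F/\OO$ vanishing on $A_k$ and on all $K_j$ with $j\ne k$. By the Jacobi identity,
$$A^\lambda=\{x\in K\mid\lambda([K,x])=0\}$$
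is a graded subalgebra. The module $K_k/A^\lambda_k$ embeds in $\Hom(K_0,F/\OO)$, so its rank is at most $r$. If $k<j<n$, then $i=n+k-j$ also satisfies $k<i<n$. Since $\lambda([A_i,A_j])=0$, we have a map $A_j\to\Hom(K_i/A_i,F/\OO)$ whose kernel lies in $A^\lambda$. Hence $\rk K_j/A^\lambda_j\le2m$.

Thus $A^\lambda$ satisfies the hypothesis for $k-1$, with $\max\{r,2m\}$ in place of $m$. For a suitable $t$ the ideal $B=\rho_t^{a_{k-1}}(K)$ therefore lies in every $A^\lambda$. This means that $[K,B]_k\le A$. In particular, $A$ contains the $k$-th component of $D=\rho_t(B)\le[B,B]$. So $A\cap D$ satisfies the hypothesis for $k-1$ in $D$, and $\rho_t^{a_{k-1}}(D)\le A$. It remains to note that $a_k=2a_{k-1}+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-lie}]
Lemma~\ref{l-kr} with $k=n-1$ and $A=0$ gives $\rho_t^{2^n}(L)=0$ for some $(n,r)$-bounded $t$. Let $\bar K=K/\rho_t(K)$ be a factor of the resulting series. The images of the subalgebras $A(x)$ in $\bar K$ have zero intersection. By Lemma~\ref{l-few}, the intersection of at most $r$ of them meets $\bar K_0$ trivially. Intersecting it with its images under the powers of $\f$, we obtain a graded subalgebra of $(c,n,r)$-bounded corank in $\bar K$ without nonzero fixed points. Its derived length is at most $2^n$ by Theorem~\ref{t-kr}. By Lemma~\ref{l-inv}, we may replace it with an ideal of $L/\rho_t(K)$ invariant under $\Aut L$, keeping this bound for the derived length and a $(c,n,r)$-bounded corank in $\bar K$.

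Hence $L$ has a series of characteristic ideals of $n$-bounded length whose factors are abelian or of $(c,n,r)$-bounded rank. The intersection of the centralizers of the factors of the second kind is the required ideal.
\end{proof}

\section{Coprime automorphisms of $p$-groups}

Throughout this section $G$ is a $p$-group on which a cyclic group $\langle\f\rangle$ of order $n$ acts, not necessarily faithfully, with $p\nmid n$ and $\rk C_G(\f)\le r$. These hypotheses pass to $\f$-invariant sections.

\begin{theorem}\label{t-R}
We have $R_t^a(G)=1$ for some $n$-bounded $a$ and some $(n,r)$-bounded~$t$.
\end{theorem}

The proof is by induction on $n$. For $n=1$ we have $\rk G\le r$. So let $n>1$, and assume the theorem for all proper divisors of $n$.

We call a number \emph{bounded} if it is bounded in terms of $n$, $r$, and the other numerical parameters of the statement at hand; it never depends on $p$. A \emph{deep} subgroup of $G$ is a subgroup $R_t^a(G)$ in which $t$ is bounded and $a$ is bounded \emph{in terms of $n$ alone}. In particular, $a$ and $t$ never depend on the modules, algebras, or normal subgroups under consideration. The intersection of two deep subgroups contains a deep subgroup of $G$. So do the derived subgroup of a deep subgroup and any deep subgroup of a deep subgroup. We use these operations only $n$-boundedly many times.

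By a \emph{$G$-module} we mean a finite $\OO[G\langle\f\rangle]$-module, so $G$-submodules are always graded. For $S\subseteq\Z/n$, a $G$-module $V$ has \emph{type $(S,m)$} if $\rk V_i\le m$ for all $i\notin S$. The type is inherited by submodules and quotients.

\begin{proposition}\label{p-mod}
If $S\ne\Z/n$, then a deep subgroup of $G$ acts trivially on all $G$-modules of type $(S,m)$.
\end{proposition}

This implies Theorem~\ref{t-R}. Indeed, take $A$ as in Lemma~\ref{l-std}(c). The module $A\otimes_{\Z_p}\OO$ has type $(\Z/n\setminus\{0\},r)$, so a deep subgroup centralizes $A$ and is therefore metabelian.

We prove Proposition~\ref{p-mod} by induction on $s=|S|$, for all $G$ and $m$ simultaneously. For $s=0$ it follows from Lemma~\ref{l-std}(b). From now on $1\le s<n$, and ``the induction hypothesis'' refers to this induction. Put
$$H=\{j\in\Z/n\mid S+j=S\}.$$
This is a proper subgroup of $\Z/n$, and $|S\cap(S\pm j)|<s$ for $j\notin H$.

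\subsection{Products of commuting operators}

\begin{lemma}\label{l-move}
Let $U$ be a $G$-module, let $\Z/n$ be the disjoint union of subsets $I_j$, and let $g_j\in G$. Then $U=\sum_jU_{I_j}g_j$.
\end{lemma}

\begin{proof}
Consider the endomorphism of $U$ that agrees with $g_j$ on $U_{I_j}$ for each $j$. The submodules $[U,{}_kG]$ are graded and descend to $0$. The endomorphism preserves them and is the identity on the successive quotients, so it is bijective.
\end{proof}

Up to and including Proposition~\ref{p-nil} we work under the following hypothesis.

\begin{itemize}
\item[$(*)$] $U$ is a $G$-module of type $(S,m)$, and $M$ is a Lie subalgebra of $\End U$ normalized by $G\langle\f\rangle$. The algebra $M$ is nilpotent of class at most $c$, and $\rk M_0\le m$.
\end{itemize}

A subalgebra of $M$ is called \emph{invariant} if it is normalized by $G\langle\f\rangle$. A submodule of $U$ is called \emph{invariant} if it is preserved by $G\langle\f\rangle$ and by $M$. Hypothesis $(*)$ passes to $\f$-invariant subgroups of $G$ and to invariant subalgebras of $M$. It also passes to invariant sections of $U$, with $M$ replaced by its image.

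For $X\le M$, let $X^k$ be the span of the products in $\End U$ of $k$ elements of $X$. For $K\le G$, let $[X,K]$ be the span of the elements $x^g-x$ with $x\in X$ and $g\in K$. A \emph{descendant} of $y\in M$ is an element
$$y^*=[y,x_1,\dots,x_k]^g,\qquad 0\le k<c,\quad x_i\in M,\quad g\in G.$$
The descendants of the elements of a submodule of $M_j$ span an invariant ideal of $M$.

We call a set $J\subseteq\Z/n$ \emph{blocking} if for every $i\in S$ there is $j\in J$ with $i+j\notin S$. Every set $T$ of $s$ nonzero residues is blocking, since $i+(T\cup\{0\})$ has $s+1$ elements.

\begin{lemma}\label{l-prod}
Let $J$ be a blocking set. For $j\in J$, let $y_j^*=[y_j,x_{j1},\dots,x_{jk_j}]^{g_j}$ be a descendant of an element $y_j\in M_j$. Suppose that the $y_j^*$ commute pairwise, and that they still do so after any of the entries $x_{jl}$ are deleted.
\begin{itemize}
\item[\rm (a)] The operator $\prod_{j\in J}y_j^*$ has bounded rank.
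\item[\rm (b)] This operator is zero if $U_iy_j=0$ whenever $i\notin S$ or $i+j\notin S$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition $\Z/n$ into sets $I_j$, $j\in J$, so that $i\in I_j$ implies $i\notin S$ or $i+j\notin S$. Then $\rk U_{I_j}y_j\le nm$, and in case (b) we have $U_{I_j}y_j=0$.

Let $E$ be obtained from $\OO$ by adjoining commuting variables $\varepsilon_{jl}$ of square zero, one for each $x_{jl}$. It is a free $\OO$-module of rank at most $2^{nc}$. On $U\otimes E$ consider the invertible operators
$$\theta_j=(1+\varepsilon_{j1}x_{j1})\cdots(1+\varepsilon_{jk_j}x_{jk_j})g_j .$$
By Lemma~\ref{l-move} and Nakayama's lemma, $U\otimes E=\sum_j(U_{I_j}\otimes E)\theta_j$.

Put $\hat y_j=\theta_j^{-1}y_j\theta_j$. Since $(1+\varepsilon x)^{-1}y(1+\varepsilon x)=y+\varepsilon[y,x]$, the coefficients of $\hat y_j$ are the elements obtained from $y_j^*$ by deleting some of the $x_{jl}$. So the $\hat y_j$ commute pairwise. On the $j$-th summand we may therefore apply $\hat y_j$ first, which gives
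$$(U\otimes E)\prod_j\hat y_j=\sum_j(U_{I_j}y_j\otimes E)\,\theta_j\prod_{j'\ne j}\hat y_{j'} .$$
This module has bounded rank, and it is zero in case (b). For $u\in U$, the coefficient of the product of all the $\varepsilon_{jl}$ in $u\prod\hat y_j$ is $u\prod y_j^*$. Both assertions follow.
\end{proof}

For an invariant ideal $X$ of $M$ and a characteristic subgroup $K$ of $G$, let $X(K)$ be the ideal of $M$ generated by $[X,K]$. It is invariant and lies in $X$.

\begin{lemma}\label{l-gen}
Given $q$, there is a deep subgroup $K$ with the following property. Let $X$ be an invariant ideal of $M$, let $D$ be a set of fewer than $s$ residues, and let $Y_j$ be a submodule of corank at most $q$ in $X_j$ for each $j$. Then $X(K)$ lies in the span of the descendants of the elements of the $Y_j$ with $j\notin D\cup\{0\}$.
\end{lemma}

\begin{proof}
This span $P$ is an invariant ideal, and $X/P$ is a $G$-module of type $(D,\max\{m,q\})$. By the induction hypothesis, a deep subgroup acts trivially on $X/P$.
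\end{proof}

\subsection{The case of abelian ideals}

\begin{lemma}\label{l-ab}
There is a deep subgroup $K$ such that $X(K)^{3s}=0$ for every abelian invariant ideal $X$ of $M$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of products $\prod_{j\in T}y_j^*$, where $T$ is a set of $s$ nonzero residues and $y_j^*$ is a descendant of some $y_j\in X_j$. These products commute with $X$, and they have bounded rank by Lemma~\ref{l-prod}(a). The set $\mathcal P$ is normalized by $G\langle\f\rangle$, and its span is closed under commutation with $M$. Hence
$$U^+=\sum_{b\in\mathcal P}Ub\qquad\text{and}\qquad U^-=\bigcap_{b\in\mathcal P}\ker b$$
are invariant submodules.

Let $i\notin S$. By Lemma~\ref{l-few}, $U_i^+$ is the sum of the projections to $U_i$ of at most $m$ modules $Ub$. The projection of $Ub$ lies in $\sum_kUb^{\f^k}$. So there is a sum $Q$ of boundedly many modules $Ub$ that contains $U_i^+$ for all $i\notin S$. By the same lemma, there is an intersection $Q'$ of boundedly many kernels $\ker b$ such that $Q'\cap U_i=U_i^-$ for all $i\notin S$.

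Both $Q$ and $Q'$ are preserved by $X$, and both $Q$ and $U/Q'$ have bounded rank. Hence
$$Y_j=\{y\in X_j\mid Qy=0,\ Uy\le Q'\}$$
has corank at most $q$ in $X_j$, for some bounded $q$. Choose $K$ by Lemma~\ref{l-gen} for this $q$.

Take a product of $s$ elements of $X(K)$ and expand its factors one at a time by Lemma~\ref{l-gen}. In each term, take for $D$ the set of degrees that have already appeared. We find that $X(K)^s$ lies in the span of those members of $\mathcal P$ for which $y_j\in Y_j$ for all $j\in T$. In particular,
$$UX(K)^s\le U^+\qquad\text{and}\qquad U^-X(K)^s=0.$$
On the section $\bar U=U^+/(U^+\cap U^-)$ we have $\bar U_iY_j=0$ whenever $i\notin S$ or $i+j\notin S$. So Lemma~\ref{l-prod}(b) gives $U^+X(K)^s\le U^-$. The three relations together prove the lemma.
\end{proof}

\subsection{The case of ideals of class two}

\begin{lemma}\label{l-comb}
Every set $T$ of $s$ nonzero residues contains a blocking set $J$ such that $j+j'\notin H\setminus\{0\}$ for all distinct $j,j'\in J$.
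\end{lemma}

\begin{proof}
Consider the sets $C\cup(-C)$ that meet $T$, where $C\ne H$ is a coset of $H$. If $C\ne-C$ and there is $j\in T\cap C$ with $-j\in T$, put one such pair $j,-j$ into $J$. Otherwise put one element of $T\cap(C\cup(-C))$ into $J$. In the second case $|T\cap(C\cup(-C))|\le|H|$. Indeed, either $C=-C$, or $T\cap C$ and $(-T)\cap C$ are disjoint.

The condition on sums holds by construction. Also $J\cap H=\varnothing$ and $|J+H|\ge|T\setminus H|$. Since $0\notin T$, we have $|H|>|T\cap H|$. So the set $(J\cup\{0\})+H$ has more than $s$ elements. If $i\in S$ and $i+J\subseteq S$, then $S=S+H$ contains a translate of this set, which is impossible.
\end{proof}

\begin{lemma}\label{l-two}
There is a deep subgroup $K$ with the following property. Let $X$ be an invariant ideal of $M$ such that $Z=[X,X]$ is centralized by both $G$ and $M$. Then $U$ has a series of invariant submodules of length at most $3s^2+2$ whose factors are annihilated by $[X,K]$.
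\end{lemma}

\begin{proof}
Note that $[X,K]$ annihilates every invariant section on which $K$ acts trivially.

Let $z\in Z_j$ with $j\notin H$. Then $Uz$ is an invariant submodule of type $(S\cap(S+j),m)$. By the induction hypothesis, a deep subgroup acts trivially on the sum of all these submodules. We take this sum as the lowest term of the series and factor it out. Thus we may assume that $Z_j=0$ for $j\notin H$.

Choose $K_1$ by Lemma~\ref{l-gen} with $q=m$. Put $\tilde X=X(K_1)$ and $\tilde Z=[\tilde X,X]$. We claim that a deep subgroup acts trivially on $U\tilde Z^s$.

Since $G$ and $M$ centralize $Z$, for $x,y\in X$, $x'\in M$, and $g\in G$ we have
$$[[y,x'],x]=-[y,[x,x']],\qquad[y^g,x]=[y,x^{g^{-1}}].$$
So $[y^*,X]\le[y,X]$ for every descendant $y^*$ of $y$. By Lemma~\ref{l-gen},
\begin{equation}\label{e-Z}
\tilde Z\le\sum_{j\notin D\cup\{0\}}[Y_j,X]
\end{equation}
whenever $|D|<s$ and each $Y_j$ has corank at most $m$ in $X_j$.

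Expand a product of $s$ elements of $\tilde Z$ by \eqref{e-Z}, one factor at a time. Suppose that in some term the factors already expanded have become $[y_j,x_j]$, $j\in D$. For the next factor, let $Y_{-j}$ be the centralizer of $y_j$ in $X_{-j}$ for $j\in D$, and let $Y_i=X_i$ for all other $i$. These submodules have corank at most $m$, because $\rk M_0\le m$. It follows that $\tilde Z^s$ lies in the span of products
$$z=\prod_{j\in T}[y_j,x_j],$$
where $T$ consists of $s$ nonzero residues, $y_j\in X_j$, the $x_j\in X$ are homogeneous, and $[y_j,y_{j'}]=0$ whenever $j+j'=0$.

For such a product choose $J\subseteq T$ by Lemma~\ref{l-comb}. For distinct $j,j'\in J$, either $j+j'=0$ or $Z_{j+j'}=0$. So the $y_j$ with $j\in J$ commute pairwise. The elements $[y_j,x_j]$ are central in $M$, so Lemma~\ref{l-prod}(a) applies to $\prod_{j\in J}[y_j,x_j]$. Hence $z$ has bounded rank. As $z$ is homogeneous and commutes with $G$, the image $Uz$ is a $G$-module of bounded rank. A deep subgroup acts trivially on all such modules, and the claim follows.

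On each factor $U\tilde Z^k/U\tilde Z^{k+1}$ with $0\le k<s$, the image of $\tilde X$ is abelian. By Lemma~\ref{l-ab}, there is a deep subgroup $K_2\le K_1$ such that $\tilde X(K_2)^{3s}$ annihilates these factors. We refine each of them into $3s$ invariant factors annihilated by $\tilde X(K_2)$. Finally, $[X,K_2']\le[X,K_2,K_2]\le\tilde X(K_2)$. Any deep subgroup contained in $K_2'$ and in the two deep subgroups found above has the required property.
\end{proof}

\begin{proposition}\label{p-nil}
Under hypothesis $(*)$ we have $[M,K]^e=0$ for a deep subgroup $K$ and a positive integer $e$ that depends only on $n$.
\end{proposition}

\begin{proof}
First suppose that $G$ centralizes $M^{(k)}$ for some $n$-bounded $k$. We use induction on $k$; if $k=0$, then $[M,G]=0$. Let $k\ge1$, and let $C=C_M(M^{(k)})$. For $z\in M^{(k)}$, $x\in M$, and $g\in G$ we have $[z,x^g]=[z,x]^g=[z,x]$. Hence $[M,G]\le C$.

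Apply Lemma~\ref{l-two} to the algebra $C$ and its ideal $X=C^{(k-1)}$. We obtain a deep subgroup $K_1$ and a series of length at most $3s^2+2$ such that $K_1$ centralizes the image of $C^{(k-1)}$ on each factor. By the case $k-1$, applied to $K_1$, every factor is annihilated by $[C,K_2]^{e'}$. Here $K_2$ is a deep subgroup of $K_1$ and $e'$ depends only on $n$ and $k$. Therefore $[C,K_2]^{e'(3s^2+2)}=0$. This suffices, since $[M,K_2']\le[M,K_2,K_2]\le[C,K_2]$.

In general, Proposition~\ref{p-lie} gives an invariant ideal $I$ of $M$ of bounded corank and $n$-bounded derived length. A deep subgroup acts trivially on $M/I$. So by the first part, applied to $I$, there is a deep subgroup $K$ with $[M,K]\le I$ and $[I,K]^e=0$. Then $[M,K']^e=0$.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{p-mod}}

\begin{lemma}\label{l-A}
There are a deep subgroup $K$ and an $n$-bounded positive integer $f$ such that
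$$[V,{}_f[N,K]]\le[V,{}_{2f+1}N]$$
for every $G$-module $V$ of type $(S,m)$ and every $\f$-invariant normal subgroup $N$ of $G$.
\end{lemma}

\begin{proof}
Let $e$ be as in Proposition~\ref{p-nil}; recall that it does not depend on $c$ or $m$. The $G$-module
$$U=\bigoplus_{i=0}^e[V,{}_iN]/[V,{}_{i+1}N]$$
has type $(S,(e+1)m)$. For $x\in\gamma_k(N)$, the operator $x-1$ induces an endomorphism $\bar x$ of $U$ that raises the index $i$ by $k$. This defines $G\langle\f\rangle$-equivariant homomorphisms from the factors $\gamma_k(N)/\gamma_{k+1}(N)$ to $\End U$, which take group commutators to Lie brackets. Their images span a Lie algebra $M$ of class at most $e$, and $\rk M_0\le er$ by Lemma~\ref{l-std}(a).

By Proposition~\ref{p-nil}, $[M,K_0]^e=0$ for a deep subgroup $K_0$ independent of $N$ and $V$. The image of $[N,K_0]$ under the homomorphism with $k=1$ lies in $[M,K_0]$. Hence
$$[V,{}_e[N,K_0]]\le[V,{}_{e+1}N].$$
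Applying this repeatedly to submodules of $V$, we get $[V,{}_{eq}[N,K_0]]\le[V,{}_{(e+1)q}N]$ for all $q$. This holds for every $N$, so induction on $k$ gives
$$[V,{}_{e^k}[N,{}_kK_0]]\le[V,{}_{(e+1)^k}N].$$
Choose the least $k$ with $(e+1)^k>2e^k$ and put $f=e^k$. Since $[N,\gamma_k(K_0)]\le[N,{}_kK_0]$, we can take for $K$ a deep subgroup contained in $\gamma_k(K_0)$.
\end{proof}

Fix $K$ and $f$ as in Lemma~\ref{l-A}. Put $\psi=\f^{|H|}$. On a component of degree $j$ the element $\psi$ acts as the scalar $\omega^{j|H|}$, which is $1$ exactly when $j\in H$.

\begin{lemma}\label{l-B}
There is a deep subgroup $K_1$ of $K$ with the following property. Let $N\le K_1$ be a $\f$-invariant normal subgroup of $G$ that is generated by the $G$-conjugates of $[N,\psi]$. Then
$$[V,N,N]\le[V,[N,K]]$$
for every $G$-module $V$ of type $(S,m)$.
\end{lemma}

\begin{proof}
Factoring out $[V,[N,K]]$, we assume that $[N,K]$ acts trivially on $V$. Put
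$$U=V/[V,N],\qquad U'=[V,N]/[V,N,N].$$
Let $W\le\Hom(U,U')$ be spanned by the maps induced by $x-1$, $x\in N$. Then $U'=UW$, and $K$ centralizes $W$. The natural homomorphism $N\to W$ is $G\langle\f\rangle$-equivariant, so it takes $[N,\psi]$ into $\sum_{j\notin H}W_j$. Hence $W$ is spanned by the elements $w^g$ with $g\in G$, $w\in W_j$, and $j\notin H$.

For $w\in W_j$ with $j\notin H$, the image $Uw$ is a $K$-module of type $(S\cap(S+j),m)$. Let $U''$ be the sum of all these images. By the induction hypothesis, a deep subgroup of $K$ acts trivially on $U''$.

We show that the same is true of $\bar U=U'/U''$. Take $w\in W_j$ with $j\notin H$, and $g\in G$. Let $I=S-j$, and let $I'$ be the complement of $I$ in $\Z/n$. By Lemma~\ref{l-move}, $U=U_I+U_{I'}g$, so that
$$Uw^g=U_Iw^g+(U_{I'}w)g.$$
The second summand has rank at most $nm$, since $I'+j$ is disjoint from $S$. Modulo $U''$, only the components of $w^g$ with degrees in $H$ contribute to the first summand. As $I+H=I$, the image of that summand lies in $\bar U_I$.

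Let $A$ be the image of $Uw^g$ in $\bar U$. We have shown that its projection to $\bar U_i$ has rank at most $nm$ for each $i\notin I$. Since $K$ centralizes $w^g$, it preserves $A$. The module $\sum_kA\f^k$ is the sum of the projections of $A$, and so it is a $K$-module of type $(S\cap(S-j),nm)$. These modules have sum $\bar U$, and the induction hypothesis applies to each of them.

Thus there is a deep subgroup $K_0$ of $K$, independent of $N$ and $V$, such that
$$B:=[V,N,K_0,K_0]\le[V,N,N].$$
Choose $K_1\le\gamma_3(K_0)$. If $N\le K_1$, then $B\le[V,N,N]\le[B,K_0]$. Since $K_0$ is a $p$-group, this forces $B=0$, and then $[V,N,N]=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-mod}]
Let $N$ be the normal closure of $[K_1,\psi]$ in $G$. It is $\f$-invariant and lies in $K_1$. Since $[N,\psi]\ge[K_1,\psi,\psi]=[K_1,\psi]$, it satisfies the hypotheses of Lemma~\ref{l-B}. Let $V$ have type $(S,m)$. Applying Lemma~\ref{l-B} $f$ times to submodules of $V$, and then Lemma~\ref{l-A}, we obtain
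$$[V,{}_{2f}N]\le[V,{}_f[N,K]]\le[V,{}_{2f+1}N].$$
Hence $[V,{}_{2f}N]=0$, and $\gamma_{2f}(N)$ acts trivially on $V$.

The element $\f^{|H|}$ acts trivially on $K_1/N$, and $|H|$ is a proper divisor of $n$. By Theorem~\ref{t-R} for $|H|$, a deep subgroup of $K_1$ lies in $N$. As $f$ is $n$-bounded, a deep subgroup of $G$ lies in $\gamma_{2f}(N)$. This proves the proposition, and with it Theorem~\ref{t-R}.
\end{proof}

\section{Proof of Theorem~\ref{t-nilp}}

\begin{lemma}\label{l-fpf}
A $p$-group $G$ with a fixed-point-free automorphism $\f$ such that $\f^n=1$ and $p\nmid n$ has $n$-bounded derived length.
\end{lemma}

\begin{proof}
By Theorem~\ref{t-R}, $R_t^a(G)=1$ with both $a$ and $t$ being $n$-bounded. Let $K/R_t(K)$ be a factor of this series. It is a subdirect product of the groups $K/\bigcap_iN^{\f^i}$ with $\rk K/N\le t$. These have rank at most $nt$, and $\f$ is fixed-point-free on them. By Theorem~\ref{t-sha}, their derived lengths are $n$-bounded.
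\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-nilp}]
The rank and the derived length of a nilpotent group are the maxima of those of its Sylow subgroups. So we may assume that $G$ is a $p$-group, provided that our bounds do not depend on $p$.

Write $\f=\alpha\beta$, where $\alpha$ is the $p'$-part and $\beta$ the $p$-part of $\f$. Put $C=C_G(\alpha)$, and let $B$ be a maximal abelian normal subgroup of the $p$-group $C\langle\beta\rangle$. On $\Omega_1(B\cap C)$ the element $\beta$ has at most $r$ Jordan blocks, each of size at most $n$. Hence $\rk B\le nr+1$. Since $B$ is its own centralizer, $C$ has $(n,r)$-bounded rank by Lemma~\ref{l-std}(b). Replacing $\f$ with $\alpha$, we may assume that $p\nmid n$.

Take $a$ and $t$ from Theorem~\ref{t-R}, and let $F=K/R_t(K)$ be a factor of the resulting series. The normal subgroups of $F$ with quotient of rank at most $t$ have trivial intersection. The group $\Omega_1(Z(C_F(\f)))$ has order at most $p^r$, so the intersection of at most $r$ of these normal subgroups meets it trivially. This intersection then meets $C_F(\f)$ trivially. Intersecting its images under the powers of $\f$, we obtain a $\f$-invariant normal subgroup $F_0$ with
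$$\rk F/F_0\le nrt,\qquad C_{F_0}(\f)=1.$$
By Lemma~\ref{l-fpf}, $F_0$ has $n$-bounded derived length. By Theorem~\ref{t-char}(b), $F$ has a characteristic subgroup of $n$-bounded derived length with quotient of $(n,r)$-bounded rank.

Thus $G$ has a characteristic series of $n$-bounded length whose factors are abelian or of $(n,r)$-bounded rank. Let $N$ be the intersection of the centralizers of the factors of the second kind. Then $G/N$ has $(n,r)$-bounded rank by Lemma~\ref{l-std}(b). Intersecting the series with $N$ gives a series with abelian factors, so $N$ has $n$-bounded derived length.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-prop}]
The group $G$ is the inverse limit of its quotients by invariant open normal subgroups. By coprimality, the centralizer in each quotient has rank at most $r$. The normal subgroups of such a quotient that satisfy the two bounds of Theorem~\ref{t-nilp} form a non-empty finite set, and these sets form an inverse system. A point of its limit defines $N$. Pro-$p$ groups of finite rank are $p$-adic analytic \cite{ddms}.
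\end{proof}

\section{Proofs of Theorems~\ref{t-rank} and~\ref{t-order}}

We write $F_h(G)$ for the $h$-th term of the Fitting series of $G$.

\begin{proof}[Proof of Theorem~\ref{t-rank}]
Mazurov and Khukhro \cite{mazk} proved that, under our hypotheses, $G/F_h(G)$ has $(n,r)$-bounded rank for some $n$-bounded $h$. In each factor of the Fitting series the centralizer of $\f$ has rank at most $r$, by Lemma~\ref{l-std}(a). Apply Theorem~\ref{t-nilp} to the first $h$ factors, and insert the derived series of the subgroups that it provides.
\end{proof}

For Theorem~\ref{t-order} we first treat $p$-groups of bounded rank. We use the following facts on pro-$p$ groups.
\begin{itemize}
\item A torsion-free pro-$p$ group of rank $t$ has a characteristic open uniform subgroup of $(p,t)$-bounded index \cite[Chs.~3,~4]{ddms}.
\item If $Q\le1+p^2M_d(\Z_p)$ is uniform, then $\log Q$ is a Lie algebra over $\Z_p$, and $Q^{p^b}=\exp(p^b\log Q)$ is uniform \cite[Chs.~4,~7]{ddms}.
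\item The derived series of such a group $Q$ and of $\log Q$ correspond under $\log$ \cite{gs}.
\end{itemize}

\begin{lemma}\label{l-unif}
Let $P$ be a $p$-group of rank at most $t$ with an automorphism $\f$ such that $\f^n=1$ and $|C_P(\f)|\le m$. Then $P$ has a characteristic subgroup of $(m,n,p,t)$-bounded index and derived length at most $2^n+2$.
\end{lemma}

\begin{proof}
Let $V$ be the subgroup given by Lemma~\ref{l-std}(c), and let $\bar P=P/C_P(V)\le\Aut V$. By Theorem~\ref{t-char}(a), it suffices to find in $\bar P$ a subgroup of bounded index and derived length at most $k=2^n$.

Write $V=\Z_p^d/\Lambda$ with $d\le t$ and $\Lambda\le p\Z_p^d$. The ring $\mathcal A=\{a\in M_d(\Z_p)\mid\Lambda a\le\Lambda\}$ maps onto $\End V$; let $\mathcal J$ be the kernel. The automorphism of $V$ induced by $\f$ lifts to a unit $\tilde\f$ of $\mathcal A$. The group $1+p^2\mathcal A$ is torsion-free of rank at most $d^2$, and its image has index at most $p^{2d^2}$ in $\Aut V$. The inverse image of $\bar P$ in $1+p^2\mathcal A$ has a characteristic uniform subgroup $Q$ of bounded index. Then $\tilde\f$ normalizes $Q$, and the image $\bar Q$ of $Q$ has bounded index in $\bar P$. Let $L=\log Q$, and let $\bar L$ be its image in $\End V$.

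If $x,y\in p^2\mathcal A$ and $x-y\in\mathcal J$, then $x^i-y^i\in p^{2i-2}\mathcal J\subseteq i!\,\mathcal J$ for all $i\ge1$. So $\exp$ and $\log$ induce mutually inverse $\f$-equivariant bijections between $p^2\End V$ and $1+p^2\End V$. Hence $\mu=|C_{\bar L}(\f)|=|C_{\bar Q}(\f)|$ is at most $m$. Multiplication by $\mu$ annihilates the ideal generated by $C_{\bar L}(\f)$, so $(\mu n\bar L)^{(k)}=0$ by Theorem~\ref{t-kr}.

The uniform group $\exp(\mu nL)$ has bounded index in $Q$. Its $k$-th derived subgroup is $\exp((\mu nL)^{(k)})$, which has trivial image in $\bar P$.
\end{proof}

\begin{proposition}\label{p-ord}
Let $G$ be a nilpotent group with an automorphism $\f$ such that $\f^n=1$ and $|C_G(\f)|\le m$. Then $G$ has a characteristic subgroup of $(m,n)$-bounded index and $n$-bounded derived length.
\end{proposition}

\begin{proof}
Let $P$ be the Sylow $p$-subgroup of $G$. If $C_P(\f)=1$, then the $p'$-part of $\f$ is also fixed-point-free on $P$, and Lemma~\ref{l-fpf} applies. Otherwise $p\le m$. For each of these primes, Theorem~\ref{t-nilp} gives a characteristic subgroup $N$ of $P$ of $n$-bounded derived length such that $P/N$ has $(m,n)$-bounded rank. It remains to apply Lemma~\ref{l-unif} to $P/N$.
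\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-order}]
Call a characteristic series \emph{admissible} if its length is $n$-bounded and each factor is abelian or of $(m,n)$-bounded order. It suffices to find such a series, since the intersection of the centralizers of its factors of bounded order is then the required subgroup. The inequality $|C_G(\f)|\le m$ and the hypothesis on Sylow subgroups pass to the factors of any characteristic series.

By Hartley's theorem \cite{har92}, the soluble radical of $G$ has $(m,n)$-bounded index. So we assume that $G$ is soluble, and use induction on the number of primes dividing both $n$ and $|G|$. If there are none, then $|G:F_h(G)|$ is $(m,n)$-bounded for some $n$-bounded $h$, by the theorem of Hartley and Isaacs \cite{hi}. Proposition~\ref{p-ord}, applied to the first $h$ Fitting factors, gives an admissible series.

Now let $p$ divide both $n$ and $|G|$, and let $P$ be a $\f$-invariant Sylow $p$-subgroup. By Proposition~\ref{p-ord}, $P$ has a normal subgroup $N$ of $(m,n)$-bounded index and $n$-bounded derived length $d$. In a soluble group, a normal subgroup of derived length $d$ of a Sylow $p$-subgroup lies in a term $O_{p',p,\dots,p',p}(G)$ with a $d$-bounded number of subscripts. This follows from \cite[Theorem~3.2.1]{hh} for $p>3$ and from \cite[Theorem~2]{har80} for $p=2,3$. Let $B$ be such a term containing $N$.

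The Sylow $p$-subgroups of $G/B$ have $(m,n)$-bounded order. In the quotient of $G/B$ by $O_{p'}(G/B)$, the largest normal $p$-subgroup contains its centralizer, so this quotient has $(m,n)$-bounded order. Thus $G$ has a characteristic series of $n$-bounded length whose factors are $p$-groups, $p'$-groups, or of $(m,n)$-bounded order. We refine the $p$-factors by Proposition~\ref{p-ord} and the $p'$-factors by induction. The result is an admissible series.
\end{proof}

\begin{remark}\label{r-last}
Without the hypothesis on Sylow subgroups, Proposition~\ref{p-ord} still gives the following. If $\f$ has order $n$, $|C_G(\f)|=m$, and $|G:F_h(G)|\le k$, then $G$ has a characteristic subgroup of $(h,k,m,n)$-bounded index and $(h,n)$-bounded derived length. Removing that hypothesis from Theorem~\ref{t-order} is therefore equivalent to the question on Fitting height raised in \cite{khu25}, namely whether one can take $h$ to be $n$-bounded and $k$ to be $(m,n)$-bounded.
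\end{remark}

\end{document}
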